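# Global $C^{1,1}$ regularity for degenerate $k$-Hessian equations under the optimal condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet problem $\sigma_k(D^2u)=f\ge0$, on a strictly $(k-1)$-convex $C^{3,1}$ domain with arbitrary $C^{3,1}$ boundary values, has an admissible solution in $C^{1,1}(\overline\Omega)$ whenever $f^{1/(k-1)}\in C^{1,1}(\overline\Omega)$. The exponent is optimal. This settles, for all $k$ and $n$, a problem posed by Ivochkina, Trudinger and Wang in 2004.

## 1. Introduction

Let $2\le k\le n$. For a symmetric matrix $A$, let $\sigma_j(A)$ be the $j$-th elementary symmetric function of its eigenvalues, and put $\Gamma_k=\{A:\sigma_1(A),\dots,\sigma_k(A)>0\}$. A function $u\in C^{1,1}$ is *admissible* if $D^2u\in\overline\Gamma_k$ a.e. A domain is *strictly $(k-1)$-convex* if the second fundamental form of its boundary lies in $\Gamma_{k-1}$. We study
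$$\sigma_k(D^2u)=f\ge0\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega. \tag{1.1}$$

For $f>0$, classical solvability is due to Caffarelli–Nirenberg–Spruck [CNS]; see also Trudinger [T]. For $f\ge0$, Krylov [K1, K2] proved global $C^{1,1}$ regularity when $f^{1/k}\in C^{1,1}$. Ivochkina, Trudinger and Wang gave a PDE proof and asked whether the condition $f^{1/(k-1)}\in C^{1,1}(\overline\Omega)$ suffices [ITW, §4.2]. No larger exponent works, by the examples of Wang [W1] and Dinew–Pliś–Zhang [DPZ]. He and Huang [HH] recall this open question in their work on degenerate Hessian equations with weights.

The answer was known to be affirmative in the following cases.

- $k=n$: Guan–Trudinger–Wang [GTW].
- Zero boundary values: Dong [D].
- Convex solutions on uniformly convex domains: Jiao–Wang [JW].
- Solutions with $\Delta u\ge1$, when the hypotheses on $f$ hold in a neighbourhood of $\overline\Omega$: Lyu [L1].
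- $k=2$: Lyu [L2].

For $3\le k\le n-1$ the general problem remained open. We solve it.

**Theorem 1.** *Let $2\le k\le n$. Let $\Omega\subset\mathbb R^n$ be a bounded strictly $(k-1)$-convex domain with $\partial\Omega\in C^{3,1}$, and let $\varphi\in C^{3,1}(\partial\Omega)$. If $f\ge0$ and $f^{1/(k-1)}\in C^{1,1}(\overline\Omega)$, then (1.1) has a unique admissible solution $u\in C^{1,1}(\overline\Omega)$. Its norm is bounded in terms of $n$, $k$, $\Omega$, $\|\varphi\|_{C^{3,1}}$ and $\|f^{1/(k-1)}\|_{C^{1,1}}$.*

We do not assume that $f^{1/(k-1)}$ has a nonnegative $C^{1,1}$ extension beyond $\overline\Omega$. Theorem 1 follows from an a priori estimate in which the right-hand side may also depend on $u$.

**Theorem 2.** *Let $\Omega,\varphi$ be as above and let $0<\psi\in C^2(\overline\Omega\times[-R-1,R+1])$. Suppose that $u\in C^4(\Omega)\cap C^3(\overline\Omega)$ is admissible, $|u|\le R$, and*
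$$\sigma_k(D^2u)=\psi(x,u)^{k-1}\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega .$$
*Then $\|u\|_{C^2(\overline\Omega)}\le C$, where $C$ depends only on $n,k,\Omega,R,\|\varphi\|_{C^{3,1}}$ and $\|\psi\|_{C^2}$, and not on $\inf\psi$.*

**Idea of the proof.** The difficulty is the double normal derivative on the boundary. Under the optimal condition, the errors in the twice differentiated equation are not controlled by the linearized operator at points where $D^2u$ is *small*.

Let $M$ be the largest eigenvalue of $D^2u$ on $\partial\Omega$. From the linearized operator at the extremal point we build a single quantity $W=\ell(x)\cdot D^2u$. The matrix $\ell(x)$ is a sum of squares of infinitesimal similarities, and it lies exactly in the dual cone of $\Gamma_k$. We then compare $W$ with a barrier. At a contact point the normal derivative of $W$ is of order $M$. If $D^2u$ is small there, the concavity of the barrier or of $\log\sigma_k$ produces a term that dominates the errors.

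## 2. Algebraic lemmas

We write $A\cdot X=\operatorname{tr}(AX)$, $|A|^2=A\cdot A$ and $A(\xi,\eta)=\xi^TA\eta$. Vectors of eigenvalues are identified with diagonal matrices. The dual cone
$$\Gamma_k^*=\{\ell:\ \ell\cdot Y\ge0\text{ for all }Y\in\Gamma_k\}$$
consists of positive semidefinite matrices. Let $T_j(A)=\partial\sigma_{j+1}/\partial A$. Then $T_j=\sigma_jI-AT_{j-1}$, and $T_j(A)(\eta,\eta)=\sigma_j(A|_{\eta^\perp})$ for $|\eta|=1$. In this section $c,C>0$ depend only on $n,k$.

We use the following standard facts [G, CNS, T, W2].

**(A1)** $\Gamma_k$ is an open convex cone and a component of $\{\sigma_k>0\}$. It is preserved by orthogonal conjugation, by taking the diagonal part, and by adding positive semidefinite matrices. Moreover $\overline\Gamma_2=\{|A|\le\operatorname{tr}A\}$.

**(A2)** If $A\in\Gamma_k$, then $T_{k-1}(A)$ is positive definite and lies in $\Gamma_k^*$, and the restrictions of $A$ to hyperplanes lie in $\Gamma_{k-1}$. If $B\in\Gamma_{k-1}$, then $\operatorname{diag}(B,t)\in\Gamma_k$ exactly when $\sigma_k(B)+t\sigma_{k-1}(B)>0$.

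**(A3)** Newton's inequality $\sigma_{j+1}\sigma_{j-1}\le\frac j{j+1}\sigma_j^2$ holds for all real vectors. The function $(\sigma_k/\sigma_1)^{1/(k-1)}$ is concave on $\Gamma_k$.

**(A4)** For $A\in\Gamma_k$ and symmetric $X$, we have $\sigma_k(A+tX)=\sigma_k(A)\prod_{i=1}^k(1+tr_i)$ with real $r_1\ge\dots\ge r_k$. The matrices $r_1A-X$ and $X-r_kA$ lie in $\overline\Gamma_k$.

Put $\|X\|_A^2=\sum r_i^2$, so that $\|X\|_AA\pm X\in\overline\Gamma_k$. For $X=I$ the $r_i$ are positive, with sum $(n-k+1)\sigma_{k-1}/\sigma_k$. Hence
$$a\cdot A\ge\frac{\sigma_k(A)}{n\,\sigma_{k-1}(A)}\operatorname{tr}a\qquad(a\in\Gamma_k^*,\ A\in\Gamma_k). \tag{2.1}$$

Set $\theta=1/(k-1)$ and $G=\sigma_k^\theta$. At a given $A\in\Gamma_k$, write $g=G(A)$, write $G',G''$ for the derivatives of $G$, and put $\mathcal G=\operatorname{tr}G'$.

**Lemma 2.1.** *We have $\mathcal G\ge c(\operatorname{tr}A)^\theta$. If $\mathcal G\le1$, then $g\ge c\,\sigma_2(A)$ and $G'\ge c\,T_1(A)$.*

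*Proof.* Let $s=\sigma_k/\sigma_{k-1}$. Then $G'=\theta gT_{k-1}/\sigma_k$ and $\mathcal G=\theta(n-k+1)g/s$. By Newton's inequality, $g^{k-1}\ge\sigma_1s^{k-1}$ and $g^{k-1}\ge\sigma_2s^{k-2}$. These give the first two claims.

Let $\sigma_{j;i}$ denote $\sigma_j$ with the $i$-th eigenvalue omitted. Then
$$\sigma_{j-1;i}\,\sigma_{j-1}-\sigma_{j-2;i}\,\sigma_j=\sigma_{j-1;i}^2-\sigma_{j-2;i}\,\sigma_{j;i}\ge0 .$$
Thus $T_{k-1}/\sigma_k\ge\dots\ge T_1/\sigma_2$, which gives the third claim. ∎

**Lemma 2.2.** *For symmetric $X$ and $0\ne\ell\in\Gamma_k^*$,*
$$G''[X,X]=\frac{(G'\cdot X)^2}{g}-\theta g\|X\|_A^2, \tag{2.2}$$
$$G''[X,X]\le 2\,|G'\cdot X|\,\frac{|\ell\cdot X|}{\ell\cdot A}. \tag{2.3}$$

*Proof.* Let $\Sigma=\sum r_i$. Then $G'\cdot X=\theta g\Sigma$ and $G''[X,X]=\theta g(\theta\Sigma^2-\sum r_i^2)$, which is (2.2).

If the $r_i$ do not all have the same strict sign, then $|\Sigma|$ is at most the sum of $k-1$ of the $|r_i|$. Hence $G''[X,X]\le0$. Otherwise we may assume $r_k>0$. Then $\sum r_i^2\ge\theta(\Sigma-r_k)^2$, so $G''[X,X]\le2\theta(G'\cdot X)r_k$. Finally, $r_k\,\ell\cdot A\le\ell\cdot X$ by (A4). ∎

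**Lemma 2.3.** *Let $A\in\Gamma_k$ and $\ell\in\Gamma_k^*$ with $\operatorname{tr}\ell\le2$.*

*(a) For every vector $\eta$,*
$$|\eta|^2\,\ell\cdot A\le C\big(T_1(A)(\eta,\eta)+\ell(\eta,\eta)\operatorname{tr}A\big).$$

*(b) For symmetric $X$, the matrix $X^\circ=X-\frac{\operatorname{tr}X}{\operatorname{tr}A}A$ satisfies*
$$|X^\circ|^2\le C\sigma_2(A)\|X\|_A^2,\qquad(\ell\cdot X^\circ)^2\le C\sigma_2(A)\|X\|_A^2\,\frac{\ell\cdot A}{\operatorname{tr}A}.$$

*Proof.* The cone $\overline\Gamma_2$ is the forward cone of the Lorentzian form $\langle Y_1,Y_2\rangle=T_1(Y_1)\cdot Y_2$, and it is self-dual for this form. For matrices of trace one,
$$2\langle Y_1,Y_2\rangle=|Y_1-Y_2|^2+2\sigma_2(Y_1)+2\sigma_2(Y_2). \tag{2.4}$$
We claim that for $Y_1,Y_2\in\overline\Gamma_k$ of trace one, with $d=\langle Y_1,Y_2\rangle\le2$,
$$\big|\sqrt{\ell\cdot Y_1}-\sqrt{\ell\cdot Y_2}\big|\le C\sqrt d. \tag{2.5}$$

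If $k=2$, then $\ell=tT_1(Z)$ with $Z\in\overline\Gamma_2$, $\operatorname{tr}Z=1$ and $0\le t\le2$. By (2.4), $\sqrt{2\langle Z,Y_i\rangle}$ is the Euclidean norm of $\big(Z-Y_i,\sqrt{2\sigma_2(Z)},\sqrt{2\sigma_2(Y_i)}\big)$. So (2.5) follows from the triangle inequality.

If $k\ge3$, let $\lambda_1\ge1/n$ be the largest eigenvalue of $Y_i$, with unit eigenvector $\eta_i$. The other eigenvalues $\lambda'$ lie in $\overline\Gamma_2$, so $d\ge\sigma_2(Y_i)\ge\lambda_1\sigma_1(\lambda')\ge|\lambda'|/n$. Hence $|Y_i-\eta_i\otimes\eta_i|\le Cd$. By (2.4), $|\eta_1-\eta_2|\le C\sqrt d$ for a suitable choice of signs. Since $\sqrt{\ell\cdot Y_i}=|\ell^{1/2}\eta_i|+O(\sqrt d)$, we obtain (2.5).

For (a), take $Y_1=A/\operatorname{tr}A$ and $Y_2=\eta\otimes\eta/|\eta|^2$.

For (b), normalize $\operatorname{tr}A=\|X\|_A=1$. Then $|\operatorname{tr}X|\le1$ and $2A\pm X^\circ\in\overline\Gamma_k$. The matrix $Y=A+X^\circ/2$ has trace one, and $Y,\,2A-Y\in\overline\Gamma_k$. Hence $\langle A,Y\rangle\le4\sigma_2(A)$ and $\ell\cdot Y\le2\,\ell\cdot A$. Apply (2.4) and (2.5) to $A$ and $Y$. ∎

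For $k<n$, the cone $\Gamma_k^*$ is not preserved by adding positive semidefinite matrices. The next two lemmas give conditions under which such an addition is allowed.

**Lemma 2.4.** *There is $C_0=C_0(n,k)$ with the following property. Let $a\in\Gamma_k^*$ have eigenvalues $a_1\le\dots\le a_n$ and trace in $[\frac12,1]$. Let $\ell=\ell'+\ell''$ with $\ell',\ell''\ge0$, and let $\nu$ be a unit vector with $\ell'\nu=0$ and $\eta:=\ell''(\nu,\nu)>0$. Suppose that the eigenvalues $0=l_1'\le\dots\le l_n'$ of $\ell'$ satisfy $l_i'\ge a_i$ for $i\ge2$, that $\ell\ge a_1I$, and that*
$$\eta\ge C_0\big(a_1+(\operatorname{tr}\ell-\operatorname{tr}a)^2\big).$$
*Then $\ell\in\Gamma_k^*$.*

*Proof.* Let $l_1\le\dots\le l_n$ be the eigenvalues of $\ell$. Put $p_i=l_i-a_i\ge0$ and $P=\sum p_i$. We have
$$\prod_i\frac{l_i+\eta}{l_i'+\eta}=\frac{\det(\ell+\eta I)}{\det(\ell'+\eta I)}\ge1+(\ell'+\eta I)^{-1}\cdot\ell''\ge2 .$$
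So $l_j-l_j'\ge(2^{1/n}-1)(l_j'+\eta)$ for some $j$. For large $C_0$ it follows, also when $j=1$, that
$$p_j\ge c(a_j+\eta)\ge cC_0P^2. \tag{2.6}$$

By (A1) it suffices to prove $(a+p)\cdot y\ge0$ for vectors $y\in\Gamma_k$. We may assume $\mu=-\min y_i>0$. Put $m=\mu P/p_j\ge\mu$. Since
$$p\cdot y\ge p_j(y_j+\mu)-\mu P,$$
we are done if $y_j\ge m$. So assume $y_j<m$, and let $y'$ be $y$ with its $j$-th entry removed. Then $(y',m)\in\Gamma_k$. We claim that
$$s:=\frac{\sigma_{k-1}(y')}{\sigma_{k-2}(y')}\ge\frac{\mu^2}{2km}.$$

If $y_j=-\mu$, then $\sigma_k(y')>\mu\sigma_{k-1}(y')$, and $s\ge\mu$ by Newton's inequality. Otherwise write $y'=(z,-\mu)$ and $q=\sigma_{k-1}(z)/\sigma_{k-2}(z)$. Then $\sigma_{k-1}(y')=(q-\mu)\sigma_{k-2}(z)$ and $\sigma_{k-2}(y')\le\sigma_{k-2}(z)$, so $s\ge q-\mu>0$. Newton's inequality gives
$$0<\frac{\sigma_k(z,-\mu,m)}{\sigma_{k-2}(z)}\le\frac{k-1}kq^2+(m-\mu)q-\mu m=(q-\mu)(q+m)-\frac{q^2}k .$$
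Hence $q-\mu\ge q^2/(k(q+m))\ge\mu^2/(2km)$, which proves the claim.

Let $w$ be $y$ with its $j$-th entry replaced by $2m$. Then $\sigma_k(w)\ge m\sigma_{k-1}(y')$, so
$$\frac{\sigma_k(w)}{\sigma_{k-1}(w)}\ge\frac{ms}{2m+s}\ge\frac{c\mu^2}m .$$
By (2.1), $a\cdot y=a\cdot w-a_j(2m-y_j)\ge c\mu^2/m-3a_jm$. Therefore, by (2.6),
$$(a+p)\cdot y\ge\mu\Big(\frac{cp_j}P-\frac{3a_jP}{p_j}-P\Big)\ge\mu P(cC_0-C)\ge0 .\qquad∎$$

**Lemma 2.5.** *For each $\delta>0$ there is $C_\delta$ with the following property. If $A\in\overline\Gamma_k$, $a\in\Gamma_k^*$, $\operatorname{tr}a=|\xi|=1$, $A(\xi,\xi)\ge\delta\operatorname{tr}A>0$ and $a\cdot A\le\operatorname{tr}A/C_\delta$, then $\xi\otimes\xi+C_\delta a\in\Gamma_k^*$.*

*Proof.* Otherwise there are such $A_i,a_i,\xi_i$, with $\operatorname{tr}A_i=1$ and $a_i\cdot A_i\le1/i$, and there are $Y_i\in\overline\Gamma_k$ with $Y_i(\xi_i,\xi_i)+i\,a_i\cdot Y_i<0$. Normalize the least eigenvalue of $Y_i$ to be $-1$. Then $Y_i(\xi_i,\xi_i)<0$ and $a_i\cdot Y_i<1/i$.

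Along a subsequence, $(A_i,a_i,\xi_i)\to(A,a,\xi)$, eigenbases of $Y_i$ converge, and each eigenvalue of $Y_i$ converges or tends to $+\infty$. Let $E$ be spanned by the limit eigenvectors with finite limit eigenvalues, and let $Y$ be the limit matrix on $E$. It has the eigenvalue $-1$. Since $a_i\ge0$, the two inequalities above show that
$$aE^\perp=0,\qquad\xi\in E,\qquad a\cdot Y\le0,\qquad Y(\xi,\xi)\le0 .$$

Put $m=k-\dim E^\perp$. Then $m\ge1$, since otherwise $tI_{E^\perp}-I_E\in\Gamma_k$ for large $t$, contradicting $a\in\Gamma_k^*$. By (A2), $Y$ and $Z=A|_E$ lie in $\overline\Gamma_m$, and $a|_E\in\Gamma_m^*$. Thus $a\cdot Y=a\cdot Z=0$, and $Y+tZ\in\partial\Gamma_m$ for all $t\ge0$. So $\sigma_m$ vanishes on the span $\Pi$ of $Y$ and $Z$. Also $Z(\xi,\xi)\ge\delta$.

Suppose $m=1$. Then $\operatorname{tr}Z=0$. For a unit $v\perp E$, the restriction of $A$ to $E\oplus\mathbb Rv$ lies in $\overline\Gamma_2$, so its norm is at most $A(v,v)$. This forces $Z=0$, a contradiction.

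Suppose $m\ge2$. Then $Y$ and $Z$ have positive trace, and their values at $\xi$ show that $\Pi$ is a plane. Every $X\in\Pi\cap\partial\Gamma_{m-1}$ has $\sigma_{m-1}(X)=\sigma_m(X)=0$. Since $\det(I+tX)$ has only real roots, all higher $\sigma_j(X)$ vanish too, and so $X\ge0$. In particular $Y\in\Gamma_{m-1}$. The two boundary rays of the sector $\Pi\cap\Gamma_{m-1}$ are positive semidefinite, so they are not opposite, and $Y$ is a positive combination of them. This contradicts the eigenvalue $-1$. ∎

The last step is a form of the known description of the faces of $\overline\Gamma_m$; compare [R].

## 3. First estimates

From now on $u$ is as in Theorem 2, and $c$, $C$ and $O(\cdot)$ depend only on the data listed there. Put
$$A=D^2u,\qquad g(x)=\psi(x,u(x))=G(A),\qquad L=G'\cdot D^2 .$$
Then $Lu_i=g_i$, $G'\cdot A=k\theta g$ and $|A|\le\Delta u$.

As in [CNS], fix $\rho\in C^3(\overline\Omega)$ with $\rho>0$ in $\Omega$, with $\rho=0$ and $D\rho\ne0$ on $\partial\Omega$, and with $-D^2\rho-3I\in\Gamma_k$. Then $L\rho\le-3\mathcal G$.

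### Gradient bound

Extend $\varphi$ to $\overline\Omega$. Comparison gives $|u-\varphi|\le C\rho$, which bounds $Du$ on $\partial\Omega$. Let $m=\max|Du|=\max u_\xi$, for a suitable unit vector $\xi$. Fix $x_*$ at distance $1$ from $\Omega$, and put $K=m/(2\max_{\overline\Omega}|x-x_*|^2)$.

If $u_\xi+K|x-x_*|^2$ is largest on the boundary, then $m\le C+m/2$. At an interior maximum $|A|\ge2K$, so Lemma 2.1 gives
$$0\ge g_\xi+2K\mathcal G\ge-C(1+m)+cm^{1+\theta}.$$
In both cases $|Du|\le C$.

### The right-hand side

We now have $|Dg|\le C$ and $|D^2g|\le C(1+\Delta u)$. A nonnegative function $F$ on $[-s_0,s_0]$ satisfies
$$|F'(0)|\le F(0)/s+s\sup|F''|\qquad(0<s\le s_0). \tag{3.1}$$
Apply this to $\psi$ in the variable $u$, along the level sets of $\rho$, and along segments of length at most $c\rho$. Near $\partial\Omega$ we obtain, for every vector $\zeta$,
$$|\zeta\cdot Dg|\le C|\zeta|\sqrt g+C|\zeta\cdot D\rho|\,|Dg|,\qquad|Dg|^2\le Cg/\rho. \tag{3.2}$$
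The second bound combines $|Dg|\le C(\sqrt g+g/\rho)$ with $|Dg|\le C$.

### Differentiating along similarities

Let $\zeta$ be an affine vector field whose derivative $Z=D\zeta$ is skew-symmetric or scalar. Put $X=\partial_\zeta A+Z^TA+AZ$. Then
$$\begin{aligned}G'\cdot X&=\zeta\cdot Dg+O(g),\\ L\big(A(\zeta,\zeta)\big)&\ge-C(1+\Delta u)-2\operatorname{tr}(G'AZ^2)-G''[X,X],\end{aligned} \tag{3.3}$$
with constants that also depend on bounds for $\zeta$ and $Z$.

To see this, let $A_t=e^{tZ^T}A(x+t\zeta(x))e^{tZ}$. Then $G(A_t)=e^{\beta t}g(x+t\zeta(x))$ with $\beta=2k\theta\operatorname{tr}Z/n$. The Hessian of $u(x+t\zeta(x))$ is given by the same formula as $A_t$, with $I+tZ$ in place of $e^{tZ}$. Hence
$$\dot A_0=X,\qquad\ddot A_0=D^2\big(A(\zeta,\zeta)\big)+(Z^2)^TA+AZ^2 .$$
Differentiating $G(A_t)$ once and twice gives (3.3).

### Boundary coordinates

Take a boundary point as the origin, with inner normal $e_n$. Greek indices run from $1$ to $n-1$. Write the boundary as $x_n=\chi(x')$, and put $\kappa=D^2\chi(0)$. By strict $(k-1)$-convexity,
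$$\operatorname{diag}(\kappa,C)-cI\in\Gamma_k. \tag{3.4}$$
Define
$$\Omega_r=\Omega\cap\{|x|<r\},\qquad\Psi=\rho+|x|^2,\qquad\xi_\alpha=e_\alpha+(\kappa x')_\alpha e_n-x_n\kappa e_\alpha .$$
Each $D\xi_\alpha$ is skew-symmetric, and $L\Psi\le-\mathcal G$. Fix a small $r_0$ such that $\rho_n,\Psi_n\ge c$ in $\Omega_{r_0}$.

**Lemma 3.1** (compare [JW, L2]). *Let $w=\zeta\cdot Du+l$, where $\zeta$ and $l$ are affine with coefficients $O(1)$ and $D\zeta$ is skew-symmetric. For $K\ge C$, the function $w-K\Psi$ has no local maximum in $\Omega_{r_0}$.*

*Proof.* At a local maximum $|Dw|\ge cK$. For large $K$ this gives $|A|\ge1$, and hence $\mathcal G\ge c$. Since $Lw=\zeta\cdot Dg$, we get $L(w-K\Psi)\ge cK-C>0$. ∎

On the boundary, the tangent vectors $\hat e_\alpha=e_\alpha+\chi_\alpha e_n$ equal $\xi_\alpha+O(|x|^2)$ and are orthonormal up to $O(|x|^2)$. Let $B(x)$ be the tangential block of $A(x)$ in their Gram–Schmidt orthonormalization. With $\tilde\varphi(x')=\varphi(x',\chi(x'))$, we have
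$$\tilde\varphi_\alpha=\hat e_\alpha\cdot Du,\qquad\tilde\varphi_{\alpha\beta}=A(\hat e_\alpha,\hat e_\beta)+u_n\chi_{\alpha\beta}. \tag{3.5}$$
Thus $|B|\le C$, and on the boundary $\xi_\alpha\cdot Du$ is affine up to $O(|x|^2)$. By Lemma 3.1 the difference is at most $C\Psi$ in absolute value in $\Omega_{r_0}$. Hence $|u_{\alpha n}(0)|\le C$.

So the tangential and mixed second derivatives are bounded on all of $\partial\Omega$. In particular $u_n$ is Lipschitz along the boundary, and (3.5) yields
$$B(x)=B(0)+\mathcal B(x')-\big(u_n(x)-u_n(0)\big)\kappa+O(|x|^2),\qquad u_{\alpha\beta\gamma}(0)=O(1), \tag{3.6}$$
where $\mathcal B$ is linear with bounded coefficients.

The next lemma uses Trudinger's extremal point device [T]. For $k=2$ it is in [L2].

**Lemma 3.2.** *There is $0\le N\le C$ such that $\sigma_k(B)+N\sigma_{k-1}(B)\ge g^{k-1}$ on $\partial\Omega$. In particular $\operatorname{diag}(B,N)\in\Gamma_k$.*

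*Proof.* Let $N$ be the maximum of $(g^{k-1}-\sigma_k(B))/\sigma_{k-1}(B)$, attained at $0$. We need only bound it above, so assume it is large. With $b=(u_{\alpha n}(0))$, the equation at $0$ reads
$$g^{k-1}=\sigma_k(B)+u_{nn}\sigma_{k-1}(B)-T_{k-2}(B)(b,b).$$
Hence $N\le u_{nn}(0)$.

Let $a=\operatorname{diag}(a',a^{nn})$ be the derivative of $F=(\sigma_k/\sigma_1)^\theta$ at $\operatorname{diag}(B(0),N)$. By concavity and homogeneity, $a\in\Gamma_k^*$, $\operatorname{tr}a\ge F(I)$, and $a'\cdot B(0)+a^{nn}N\le C$. Thus $a^{nn}\le C\operatorname{tr}a/N$, and (3.4) gives $a'\cdot\kappa\ge c\operatorname{tr}a$.

By concavity and the choice of $N$, on the boundary
$$a'\cdot(B(x)-B(0))\ge g(x)(N+\operatorname{tr}B(x))^{-\theta}-g(0)(N+\operatorname{tr}B(0))^{-\theta}.$$
Here $g=\psi(x,\varphi)$ is bounded in $C^2(\partial\Omega)$. Inserting (3.6), we find
$$\Big(a'\cdot\kappa+\frac{\theta g(0)\operatorname{tr}\kappa}{(N+\operatorname{tr}B(0))^{1+\theta}}\Big)\big(u_n(x)-u_n(0)\big)\le\big(l(x')+C|x|^2\big)\operatorname{tr}a,$$
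with $l$ linear and bounded. Since $\operatorname{tr}\kappa>0$, the first factor is at least $c\operatorname{tr}a$. Lemma 3.1 with $\zeta=e_n$ now gives $u_n-u_n(0)\le\tilde l(x')+C\Psi$ in $\Omega_{r_0}$, with $\tilde l$ linear. Hence $u_{nn}(0)\le C$. ∎

## 4. A weak interior estimate

Let
$$M=\max_{\partial\Omega}\lambda_{\max}(D^2u).$$
Estimates of the following kind, and the form of the test function, go back to Krylov and to [ITW]. For right-hand sides that extend beyond $\overline\Omega$, see [L1]. Lemma 2.5 removes the need for an extension.

**Proposition 4.1.** *For each $\delta>0$ there is $C_\delta$ such that*
$$D^2u\le CM\,D\rho\otimes D\rho+(\delta M+C_\delta)I\quad\text{in }\overline\Omega,$$
*with $C$ independent of $\delta$. In particular $|D^2u|\le C(1+M)$.*

*Proof.* Let $\gamma\in(0,\frac25)$ be a small constant, fixed below, and put $b=1/\gamma$. For $0<\epsilon<1$ define
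$$\varrho=\rho+\epsilon,\qquad V=\varrho^{-\gamma}(b\varrho I+D\rho\otimes D\rho),\qquad\Lambda_0=\max_{x\in\overline\Omega,\ \xi\ne0}\Big(\frac{A(\xi,\xi)}{V(\xi,\xi)}+|Du|^2\Big).$$
Since $V\le CI+\epsilon^{-\gamma}D\rho\otimes D\rho$, it suffices to show that $\Lambda_0\le C\epsilon^\gamma M+C_\epsilon$. If the maximum is attained on the boundary, this follows from $A\le CI+CM\,D\rho\otimes D\rho$ there.

Suppose it is attained at an interior point $x_0$ and a unit vector $\xi_0$. Put $\Lambda=\Lambda_0-|Du(x_0)|^2$, which we may assume is large in terms of $\epsilon$. At $x_0$ we have $A\le\Lambda V$ and $A\xi_0=\Lambda V\xi_0$. Hence
$$c_\epsilon\Lambda\le A(\xi_0,\xi_0)\le\Delta u\le C_\epsilon\Lambda,\qquad\mathcal G\ge c_\epsilon\Lambda^\theta .$$
Freeze $a=G'/\mathcal G$ at $x_0$, and write $\mathcal L=a\cdot D^2$ and $|v|_a^2=a(v,v)$. At $x_0$ define
$$m=-\mathcal L\rho\ge3,\quad p=D\rho,\quad z=p\cdot\xi_0,\quad s=\frac{\gamma z}\varrho,\quad t=\frac{|z|\,|p|_a}\varrho,\quad y=b\varrho\xi_0+zp .$$
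Extend $\xi_0$ to the field $\xi(x)=\xi_0+s(x-x_0)$. Write $v=V(\xi,\xi)=\varrho^{-\gamma}w$, where $w=b\varrho|\xi|^2+(\xi\cdot D\rho)^2$.

At $x_0$ we compute
$$Dw=bp+2zD^2\rho\,\xi_0+2sy,$$
$$\mathcal Lw=-bm+4bs\,a(p,\xi_0)+2b\varrho s^2-4szm+2|D^2\rho\,\xi_0+sp|_a^2+O(1),$$
$$\varrho^\gamma\mathcal Lv=\mathcal Lw-\frac{2\gamma}\varrho a(p,Dw)+w\Big(\frac{\gamma m}\varrho+\gamma(1+\gamma)\frac{|p|_a^2}{\varrho^2}\Big).$$
Substituting $b\xi_0=(y-zp)/\varrho$ gives
$$\begin{aligned}\varrho^\gamma\mathcal Lv\le{}&-(b-1)m+C+C\gamma t-\gamma(3-5\gamma)t^2\\&-\gamma(3m-2)\frac{z^2}\varrho-(1-\gamma)\frac{|p|_a^2}\varrho+C_{\epsilon,\gamma}|y|_a,\end{aligned}$$
with $C$ independent of $\gamma$ and $\epsilon$. Fix $\gamma$ so small that the right side is at most $-1+C_\epsilon|y|_a$.

Let $U=A(\xi,\xi)$ and $\mathcal E=a\cdot A^2$. Since $A\xi_0=\Lambda\varrho^{-\gamma}y$, we have $\Lambda|y|_a\le C\sqrt{\mathcal E}$. Also $\mathcal L|Du|^2\ge2\mathcal E-C$ and $\big|D|Du|^2\big|_a\le C\sqrt{\mathcal E}$. Now $U\le(\Lambda_0-|Du|^2)v$, with equality at $x_0$. So at $x_0$ we have $|DU|\le C_\epsilon\Lambda$ and
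$$\mathcal LU\le-c_\epsilon\Lambda-c_\epsilon\mathcal E+C_\epsilon\sqrt{\mathcal E}+C_\epsilon\le-c_\epsilon\Lambda+C_\epsilon. \tag{4.1}$$

For a lower bound, apply (3.3) to $\xi$, for which $X=\partial_\xi A+2sA$. Then $|G'\cdot X|\le C_\epsilon$ and $X(\xi_0,\xi_0)=\xi_0\cdot DU$. Since $a\cdot A\le C$ and $\Lambda$ is large, Lemma 2.5 shows that $\ell=\xi_0\otimes\xi_0+C_\epsilon a$ lies in $\Gamma_k^*$.

We have $|\ell\cdot X|\le C_\epsilon\Lambda$ and $\ell\cdot A\ge c_\epsilon\Lambda$. So (2.3) gives $G''[X,X]\le C_\epsilon$, and (3.3) gives
$$\mathcal LU\ge-C_\epsilon\Lambda/\mathcal G\ge-C_\epsilon\Lambda^{1-\theta}.$$
Together with (4.1), this yields $\Lambda\le C_\epsilon$. ∎

## 5. The double normal derivative

To prove Theorem 2 it remains to bound $M$. Let $\varepsilon>0$ be a small constant depending only on the data, and put
$$K=\varepsilon M,\qquad r=\varepsilon^2 .$$
Constants $c,C$ do not depend on $\varepsilon$, while $C_\varepsilon$ may. We assume that $M$ exceeds a large constant depending on $\varepsilon$ and the data, and derive a contradiction. The notation $o(M)$ refers to $M\to\infty$, uniformly in the solution.

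By Proposition 4.1, $|A|\le CM$ and the second largest eigenvalue of $A$ is at most $o(M)$. The sum of all eigenvalues but the largest is positive, so
$$A\ge-o(M)I\quad\text{in }\overline\Omega. \tag{5.1}$$

### Step 1. The extremal point

Let $M$ be attained at $0\in\partial\Omega$. Let $A(0)$ have eigenvalues $M=\lambda_1\ge\dots\ge\lambda_n$ and orthonormal eigenvectors $e=v_1,v_2,\dots,v_n$. All entries of $A(0)$ other than $u_{nn}$ are bounded. Hence
$$u_{nn}(0)=M+O(1),\qquad\lambda_i=O(1)\ \ (i\ge2),\qquad e=e_n+O(1/M).$$
At $0$ write $a=G'/\mathcal G=\sum a_iv_i\otimes v_i$, so that $0<a_1\le\dots\le a_n$ and $\sum a_i=1$. For $i\ge2$ write $v_i=\tau_i+t_ie$ with $\tau_i\perp e_n$. Define
$$Q=\sum_{i\ge2}a_i\,\tau_i\otimes\tau_i,\qquad\delta=a_1+\sum_{i\ge2}a_it_i^2=\frac{a(e_n,e_n)}{(e\cdot e_n)^2}.$$
We claim that
$$\delta\le C/M,\qquad a_1\le C\delta/M,\qquad a_2\ge2a_1. \tag{5.2}$$

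The first bound follows from $a\cdot A(0)=k\theta g/\mathcal G\le C$.

For the second, note that $g^{k-1}-\sigma_k(B)=(AT_{k-1})(e_n,e_n)$ at $0$. So Lemma 3.2 says that $\sum\lambda_ia_i(v_i\cdot e_n)^2\le Na(e_n,e_n)$. Hence $Ma_1\le C\delta$.

For the third, let $q=(\sigma_{k-1}/\sigma_{k-2})(\lambda_3,\dots,\lambda_n)$. Then $q\le C$ by Newton's inequality, $\lambda_2+q>0$, and $a_2/a_1=(M+q)/(\lambda_2+q)\ge2$.

Next we use the extremality. Since $u_{ee}\le M$ on $\partial\Omega$ with equality at $0$, we have $u_{ee\alpha}(0)=0$. The matrix $\bar a=Q+\delta e\otimes e$ differs from $a$ by $e\otimes\tau+\tau\otimes e$, with $\tau\perp e_n$. Therefore, at $0$,
$$\bar a\cdot\partial_eA=a\cdot\partial_eA=g_e/\mathcal G=O(1).$$
Also $\bar a\cdot\partial_\alpha A(0)=O(1)$ by (3.6). Consequently
$$\bar a\cdot\partial_nA(0)=O(1). \tag{5.3}$$

The eigenvalues of $Q$ on $e_n^\perp$ are those of the Gram matrix of the vectors $\sqrt{a_i}\,\tau_i$. That matrix is $\operatorname{diag}(a_2,\dots,a_n)+w\otimes w$, with $w_i=\sqrt{a_i}\,t_i$. After rotating the tangential coordinates we may therefore assume
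$$Q=\sum q_\alpha e_\alpha\otimes e_\alpha,\qquad a_{\alpha+1}\le q_\alpha\le a_{\alpha+1}+\delta .$$
Thus $Q$ is within $C\delta$ of $\operatorname{diag}(a_2,\dots,a_n,a_1)\in\Gamma_k^*$. Lemma 3.2 and (3.4) give
$$Q\cdot B(x)\ge-C\delta,\qquad\varkappa:=Q\cdot\kappa\ge c. \tag{5.4}$$

### Step 2. A matrix field in the dual cone

For a constant $b_0\ge1$, define
$$\ell(x)=\sum_\alpha q_\alpha\,\xi_\alpha\otimes\xi_\alpha+\delta\,e\otimes e+b_0\,x\otimes x+\varepsilon^2|x|^2I .$$
Then $\ell=\sum_m\zeta_m\otimes\zeta_m$, where $\zeta_m$ runs through the fields
$$\sqrt{q_\alpha}\,\xi_\alpha,\qquad\sqrt\delta\,e,\qquad\sqrt{b_0+\varepsilon^2}\;x,\qquad\varepsilon(x_ie_j-x_je_i)\ \ (i<j).$$
Each $Z_m=D\zeta_m$ is skew-symmetric or scalar. Put $\omega=|x_n|+|x|^2$.

**Lemma 5.1.** *For a suitable $b_0\le C$ and all $|x|\le2r$, we have $\ell(x)\in\Gamma_k^*$ and $\operatorname{tr}\ell(x)\le2$. Moreover, for all $Y\in\overline\Gamma_k$ and all $m$,*
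$$Y(\zeta_m,e_n)^2\le C\operatorname{tr}Y\,\big(\ell\cdot Y+(\delta+\omega)\operatorname{tr}Y\big). \tag{5.5}$$

*Proof.* The Gram matrix of the $\xi_\alpha$ is $I+O(\omega)$. Their span has a unit normal $\nu=e_n+O(|x|)$. So the nonzero eigenvalues of $\ell'=\sum q_\alpha\xi_\alpha\otimes\xi_\alpha$ are at least $(1-C_1\omega)a_{\alpha+1}$, for some $C_1\le C$. The vectors $\xi_1,\dots,\xi_{n-1},e$ are nearly orthonormal, so by (5.2)
$$\ell\ge\tfrac12\min(a_2,\delta)I\ge a_1I .$$

We apply Lemma 2.4 to $(1-C_1\omega)a$ and $\ell''=\ell-\ell'$. Since $\omega\le|x\cdot\nu|+C|x|^2$,
$$\big(\operatorname{tr}\ell-(1-C_1\omega)\big)^2\le C\big(\delta^2+(x\cdot\nu)^2+b_0^2|x|^4\big),$$
with $C$ independent of $b_0$. On the other hand,
$$\ell''(\nu,\nu)\ge\tfrac12\delta+b_0(x\cdot\nu)^2+\varepsilon^2|x|^2 .$$
Choose $b_0$ large, then $\varepsilon$ small, then $M$ large. By (5.2) and $|x|\le2\varepsilon^2$, the hypotheses of Lemma 2.4 hold. Hence $\ell\in\Gamma_k^*$, and clearly $\operatorname{tr}\ell\le2$.

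The fields other than $\sqrt{q_\alpha}\,\xi_\alpha$ satisfy $|\zeta_m|^2\le C(\delta+\omega)$, so (5.5) is immediate for them. For the rest, orthonormalize the $\xi_\alpha$ to get $f_\alpha=\xi_\alpha+O(\omega)$, and put
$$\hat a=\sum a_{\alpha+1}f_\alpha\otimes f_\alpha+a_1\nu\otimes\nu=\ell+O(\delta+\omega).$$
Every rotation of $\hat a$ lies in $\Gamma_k^*$. Rotating by an angle $t$ in the plane of $f_\alpha$ and $\nu$ gives
$$0\le\hat a\cdot Y+(a_{\alpha+1}-a_1)\big(2tY(f_\alpha,\nu)+Ct^2\operatorname{tr}Y\big)\qquad(t\in\mathbb R).$$
Hence $(a_{\alpha+1}-a_1)Y(f_\alpha,\nu)^2\le C\operatorname{tr}Y\;\hat a\cdot Y$. Now (5.5) follows from $q_\alpha\le a_{\alpha+1}-a_1+2\delta$ and $|Y(\xi_\alpha,e_n)-Y(f_\alpha,\nu)|\le C|x|\operatorname{tr}Y$. ∎

Define
$$W=\ell\cdot A=\sum_mA(\zeta_m,\zeta_m).$$
We have $\ell(0)=\bar a$, and $\partial_n\ell(0)$ has only tangential entries. So (5.3) gives
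$$W_n(0)=O(1). \tag{5.6}$$

### Step 3. Boundary values of $W$

Define $p\perp e_n$ by $p\cdot x=Q\cdot\mathcal B(x')$, with $\mathcal B$ as in (3.6). Put
$$H(x)=Q\cdot B(0)+\delta M+p\cdot x-\varkappa\big(u_n(x)-u_n(0)\big).$$
Then $|p|+|H|\le C$ and $H(0)=W(0)$. On $\Sigma=\partial\Omega\cap\{|x|\le r\}$, (3.6) gives $H=Q\cdot B+\delta M+O(|x|^2)$.

On $\Sigma$ the normal components of $\xi_\alpha$ and $x$ are $O(|x|^2)$. The tangential and mixed second derivatives are bounded, and $u_{ee}\le M$. Thus
$$W\le Q\cdot B+\delta M+C(1+\varepsilon^2M)|x|^2 .$$
Together with (5.4), this gives
$$W\le H+K\Psi\quad\text{and}\quad H+K\Psi\ge\tfrac12(\delta M+K|x|^2)\qquad\text{on }\Sigma. \tag{5.7}$$

The functions $\xi_\alpha\cdot D\rho$ and $x\cdot D\rho$ are Lipschitz and are $O(|x|^2)$ on the boundary. So they are $O(\Psi)$ in $\overline{\Omega_r}$, and
$$\ell(D\rho,D\rho)\le C(\delta+\Psi^2+\varepsilon^2|x|^2). \tag{5.8}$$
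Since $\Psi\le C\varepsilon^2$, Proposition 4.1 gives $W\le C\varepsilon^2M\Psi+o(M)$. Hence
$$W\le K\Psi\qquad\text{on }\overline\Omega\cap\{|x|=r\}. \tag{5.9}$$

Let $h=\min_\Sigma(H+K\Psi)\le H(0)\le C$. By (5.7) the minimum is attained at a point $\bar x$ with $|\bar x|<r$, where $W\le h$ and $M(\delta+|\bar x|^2)\le C_\varepsilon h$. The tangential derivatives of $H+K\Psi$ vanish at $\bar x$, so
$$p_\alpha=\varkappa A(\xi_\alpha,e_n)+O(M|\bar x|).$$
Applying (5.5) at $\bar x$, we obtain
$$Q(p,p)\le C_\varepsilon Mh. \tag{5.10}$$
(A similar use of a boundary minimum appears for $k=2$ in [L2].)

On $\{|x|=r\}$ we have $H+K\Psi\ge Kr^2-C\ge h$. So Lemma 3.1, applied to $-H$, gives $H+K\Psi\ge h$ in $\Omega_r$. Since $h\ge\delta M/2\ge K\delta$,
$$P:=H+2K\Psi\ \ge\ h+K\Psi\ \ge\ K(\delta+\Psi). \tag{5.11}$$

### Step 4. The main comparison

Put
$$S=K\rho,\qquad z=S/P\in[0,1],\qquad\Phi=P+2S-S^2/P\ \ge P .$$

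**Proposition 5.2.** *$W\le\Phi$ in $\overline{\Omega_r}$.*

*Proof.* By (5.7), (5.9) and (5.11), the inequality holds on $\partial\Omega_r$. Suppose that $W-\Phi$ has a positive maximum at $x\in\Omega_r$. We compute at this point. There $W\ge P$ and
$$DW=(1+z^2)DP+2(1-z)DS. \tag{5.12}$$
With $\eta=DS-zDP$, we also have
$$LW\le(1+z^2)LP+2(1-z)LS-\frac2PG'(\eta,\eta)\le C-2K\mathcal G-\frac2PG'(\eta,\eta).$$

Let $X_m=\partial_{\zeta_m}A+Z_m^TA+AZ_m$. The matrices $G'$ and $A$ commute, and $G'\cdot A=k\theta g$. So (5.1) gives $|G'A|\le C+o(M)\mathcal G$. By Lemma 2.1, $\Delta u\le CM^{1-\theta}\mathcal G$. Summing (3.3) over $m$, we therefore get
$$K\mathcal G+\frac2PG'(\eta,\eta)\le C+\sum_mG''[X_m,X_m]. \tag{5.13}$$

*First-order bounds.* Put $\varsigma^2=\delta+|x|^2$. By (5.11), $K\varsigma^2\le P\le W$. Since $\omega\le C\Psi$, (5.5) and (5.11) give
$$A(\zeta_m,e_n)^2\le C_\varepsilon W\Delta u. \tag{5.14}$$
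We have $DH=p-\varkappa Ae_n$ and $\ell(p,p)\le2Q(p,p)+C\varsigma^2$. By (5.8), $\ell(D\rho,D\rho)\le C\varsigma^2$. Using (5.10), (5.14) and $h\le W$, we conclude that
$$\ell(v,v)\le C_\varepsilon MW\qquad\text{for }v=DP,\ DS,\ DW,\ \eta. \tag{5.15}$$

Next,
$$\ell\cdot X_m=\zeta_m\cdot DW-(\partial_{\zeta_m}\ell)\cdot A+\ell\cdot(Z_m^TA+AZ_m).$$
Freeze $A=A(x)$ and consider, for $|s|\le r$, the functions
$$s\mapsto\ell(x+se_j)\cdot A,\qquad s\mapsto\ell(x)\cdot\big(e^{sZ_m^T}Ae^{sZ_m}\big).$$
They are nonnegative by Lemma 5.1. They equal $W\le C\Delta u$ at $s=0$, and their second derivatives are $O(\Delta u)$. By (3.1), their first derivatives at $0$ are bounded by $C_\varepsilon\sqrt{W\Delta u}$. Hence
$$|\ell\cdot X_m|\le C_\varepsilon\sqrt{MW}. \tag{5.16}$$
Finally, (3.2) and (3.3) give
$$|G'\cdot X_m|\le C\sqrt g+C\varsigma|Dg|. \tag{5.17}$$

*The Hessian is small.* If $\varsigma^2\le g$, then (2.2) and (5.17) give $G''[X_m,X_m]\le C$. If $\varsigma^2>g$, then (2.3), (5.16) and (5.17) give
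$$G''[X_m,X_m]\le C_\varepsilon\varsigma\sqrt{M/W}\le C_\varepsilon .$$
So the right side of (5.13) is at most $C_\varepsilon$, and $\mathcal G\le C_\varepsilon/M$. By Lemma 2.1,
$$\Delta u\le1,\qquad g\ge c\,\sigma_2(A),\qquad G'\ge c\,T_1(A). \tag{5.18}$$
In particular $|DH|\le C$, and therefore
$$cK\le S_n\le P_n\le3S_n. \tag{5.19}$$

*Case 1: $z\le1/4$.* By (5.19), $\eta_n\ge cK$. By (5.13) and (5.18), $T_1(A)(\eta,\eta)\le C_\varepsilon P\le C_\varepsilon W$. Lemma 2.3(a) and (5.15) now give
$$cK^2W\le|\eta|^2W\le C_\varepsilon W+C_\varepsilon MW .$$
Since $K=\varepsilon M$, this is false for large $M$.

*Case 2: $z>1/4$.* Now $K\varsigma^2\le P<4K\rho$. So (3.2) and (5.17) give $(G'\cdot X_m)^2\le Cg$. Inserting (2.2) into (5.13) gives $g\|X_m\|_A^2\le C$ for every $m$. By (5.18), $\sigma_2(A)\|X_m\|_A^2\le C$.

By Lemma 2.3(b), we can write $X_m=\mu_mA+X_m^\circ$ with
$$|X_m^\circ|\le C,\qquad|\ell\cdot X_m^\circ|\le C\sqrt{W/\Delta u}.$$
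Pairing with $\ell$ and using (5.16), we get
$$|\mu_m|\le C_\varepsilon\sqrt{M/W}+C/\sqrt{W\Delta u}.$$
With (5.14) and $\Delta u\le1$, this yields $|X_m(\zeta_m,e_n)|\le C_\varepsilon\sqrt M$. By the symmetry of third derivatives, and since $|A|\le1$,
$$W_n=\sum_m(\partial_{\zeta_m}A)(\zeta_m,e_n)+\partial_n\ell\cdot A=\sum_mX_m(\zeta_m,e_n)+O(1)\le C_\varepsilon\sqrt M .$$
But (5.12) and (5.19) give $W_n\ge c\varepsilon M$. This is again a contradiction for large $M$. ∎

### Step 5. Conclusion

At the origin $W=H=\Phi$. So Proposition 5.2, (5.4) and (5.6) give
$$-C\le W_n(0)\le\Phi_n(0)=-\varkappa\,u_{nn}(0)+4K\rho_n(0)\le-cM+C\varepsilon M+C .$$
The constants do not depend on $\varepsilon$. For small $\varepsilon$ and large $M$ this is impossible. Hence $M$ is bounded in terms of the data, and Proposition 4.1 completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 1

Extend $f^{1/(k-1)}$ to a $C^{1,1}$ function on $\mathbb R^n$, with no sign condition outside $\overline\Omega$. Mollifying and adding small constants, we obtain smooth functions $g_j$ that are positive on $\overline\Omega$, bounded in $C^2(\overline\Omega)$, and converge uniformly to $f^{1/(k-1)}$.

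We use the nondegenerate existence theorem [CNS], [T, Theorem 1.1]: for $\Omega$ and $\varphi$ as in Theorem 1 and a positive right-hand side in $C^{1,1}(\overline\Omega)$, problem (1.1) has an admissible solution in $C^{3,\alpha}(\overline\Omega)$. Let $u_j$ be the solution with right-hand side $g_j^{k-1}$. It is smooth in $\Omega$, and $|u_j-\varphi|\le C\rho$. By Theorem 2, $\|u_j\|_{C^2(\overline\Omega)}\le C$.

A subsequence converges in $C^1(\overline\Omega)$, and weakly-$*$ in $W^{2,\infty}$, to some $u\in C^{1,1}(\overline\Omega)$ with $u=\varphi$ on $\partial\Omega$. Since $\overline\Gamma_k$ is closed and convex, $u$ is admissible. By the weak continuity of minors, $\sigma_k(D^2u)=f$ a.e.

Uniqueness follows from the comparison principle for Hessian measures [TW, Theorem 3.1]: continuous $k$-convex functions with the same Hessian measure and the same boundary values coincide. ∎
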